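# Random Set Quantile Sparsification for Stochastic Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the stochastic matching problem, each edge of a known weighted graph is realized independently with probability at least $p$. One must choose in advance a subgraph of small maximum degree that preserves a $1-\varepsilon$ fraction of the expected maximum matching weight. It has been an open question whether degree proportional to $1/p$ suffices for fixed $\varepsilon$, and whether degree polynomial in $1/\varepsilon$ and $1/p$ suffices. We answer both questions affirmatively for arbitrary weighted graphs. Degree $O(\ln(1/\varepsilon)/(\varepsilon p)+\varepsilon^{-18})$ is sufficient, and for $p\le1/2$ degree $\Omega(1/(\varepsilon p))$ is necessary. For small $p$, this determines the optimal degree up to a factor $\ln(1/\varepsilon)$. A polynomial-time sampling rule attains degree $\mathrm{poly}(1/\varepsilon)/p$. The use of a quantile is suggested by the random set quantile approach of Khan, Komarova and Nekipelov (2026). Each vertex is priced at a quantile of its random marginal value, and an edge is retained when its weight exceeds the prices of its endpoints by a small margin.

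**Keywords:** Stochastic matching, Sparsification, Random set quantile, Nonadaptive queries, Kidney exchange.

**JEL Classification:** C61, C78, D47.

## 1 Introduction

Stochastic matching models markets in which a proposed match must pass a costly test, as in kidney exchange. The planner selects all tests at once and then matches participants using the pairs that passed. Blum et al. (2015) showed that a number of tests per participant independent of market size secures almost half of the full-information optimum. In this paper we ask how many tests secure a $1-\varepsilon$ fraction when each test succeeds with probability at least $p$.

About $1/p$ tests are needed to see even one success. Previous bounds for a $1-\varepsilon$ guarantee are much larger, and none is polynomial in both $1/\varepsilon$ and $1/p$. The difficulty is dependence. Two vertices may each be available often without being available together, so testing the edge between them is almost always wasted. The paper has three contributions.

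The first is a bound on this dependence. We give each vertex a slightly randomized outside offer and consider the random set of vertices that an optimal matching leaves unmatched. In a weighted sense, few pairs of vertices have strongly correlated membership in this set (Theorem 3.1). The bound does not involve degrees, realization probabilities or the range of the weights.

The second is a nearly optimal degree bound. We place each offer at the $\varepsilon$-quantile of the vertex's marginal value. Edges whose weight is covered by the offers at their endpoints can then be discarded. After a small further deletion, the remaining edges have degree $O(\ln(1/\varepsilon)/(\varepsilon p)+\varepsilon^{-18})$ (Theorem 4.1). Degree of order $1/(\varepsilon p)$ is necessary even in unweighted bipartite graphs (Proposition 2.1).

The third is a feasible procedure. The offers come from a fixed point theorem, but they also serve to analyze a simple sampling rule that never computes them. This rule runs in polynomial time and has degree $O(\ln(1/\varepsilon)(\varepsilon^{-3}/p+\varepsilon^{-9}))$ (Theorem 4.2).

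The closest earlier results are of two kinds. With degree linear or nearly linear in $1/p$, the guarantees are constants below one. They include $1/2-\varepsilon$ (Assadi, Khanna and Li, 2016) and $2/3-\varepsilon$ (Assadi and Bernstein, 2019) for unweighted graphs, about $0.73$ for unweighted bipartite graphs (Behnezhad, Blum and Derakhshan, 2022), and $0.68$ for weighted graphs (Derakhshan and Saneian, 2025).

The guarantee $1-\varepsilon$ was first obtained by Behnezhad, Derakhshan and Hajiaghayi (2020) and was extended to weighted graphs by Behnezhad and Derakhshan (2020), both with degree superpolynomial in $1/p$. For unweighted graphs, Azarmehr et al. (2025) reduced the degree to a polynomial in $1/p$ whose exponent grows with $1/\varepsilon$. These are the strongest bounds known to us, although this account may miss very recent preprints.

Our use of a quantile is suggested by work on partial identification. Khan, Komarova and Nekipelov (2026) study a set of sample maximizers that remains random in the limit. They recover a deterministic target by thresholding its membership probabilities, which they control by comparing a maximizer with a partly reversed competitor. Our prices can be read as a similar thresholding, and our switches along alternating paths loosely resemble their reversals. Their argument rests on a Gaussian symmetry that is absent here. None of their theorems is used.

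Several other ingredients are borrowed. Sampling optimal matchings and separating frequent from rare edges follow Behnezhad et al. (2019). Derakhshan, Durvasula and Haghtalab (2023) threshold vertex membership probabilities for stochastic vertex cover. Prices that clear a market in expectation appear in Hylland and Zeckhauser (1979). Our covariance calculation is a vector form of the inequality of Efron and Stein (1981).

Section 2 gives the model and the lower bound. Section 3 studies matchings with outside offers. Section 4 constructs the sparsifier and its feasible version, and Section 5 concludes. Proofs are collected in the Appendix.

## 2 General setting

Let $G=(V,E)$ be a finite simple graph with at least one edge and with weights $w_e>0$. For $F\subseteq E$, let $w(F)$ be its total weight, $\mu(F)$ the largest weight of a matching in $F$, and $\nu(F)$ the largest cardinality of a matching in $F$. We write $F-e$ for the removal of an edge and $F-v$ for the removal of all edges at a vertex.

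**Condition 1.** Each edge $e$ belongs to the realized set $\mathcal R$ independently, with known probability $p_e\ge p>0$.

Write $\mathrm{OPT}=\mathbb E\mu(\mathcal R)$. Let $M^*$ be a maximum weight matching of $\mathcal R$, computed by a fixed deterministic algorithm, and let $q_e=\mathbb P(e\in M^*)$. Then
$$
\sum_e q_ew_e=\mathrm{OPT},\qquad \sum_{e\ni v}q_e\le1\quad\text{for every }v.
$$

**Definition 1.** A set $H\subseteq E$ is an *$\varepsilon$-sparsifier* if $\mathbb E\mu(H\cap\mathcal R)\ge(1-\varepsilon)\mathrm{OPT}$. Let $D(\varepsilon,p)$ be the least integer such that every instance satisfying Condition 1 has an $\varepsilon$-sparsifier of maximum degree at most $D(\varepsilon,p)$.

Throughout, $0<\varepsilon\le1/2$, and implied constants are absolute.

### 2.1 Illustrative design

Take a complete bipartite graph with $n$ vertices on each side, called the core, and attach $j$ private leaves to each core vertex. All weights are one and all realization probabilities are $p$. A core vertex is *stranded* if none of its leaf edges is realized, which has probability $\rho=(1-p)^j$.

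Core edges are useful only between stranded vertices. A vertex that tests $D$ core edges finds on average $Dp\rho$ realized edges to stranded partners. When $\rho$ is a moderate multiple of $\varepsilon$, these matches cannot be neglected.

**Proposition 2.1.** *If $p\le1/2$ and $\varepsilon\le1/16$, then $D(\varepsilon,p)\ge1/(32\varepsilon p)$. The bound holds already for unweighted bipartite graphs.*

This example is elementary and may be folklore. It shows that the edges a vertex needs are determined by its unfavorable outcomes, down to probability of order $\varepsilon$. This is the reason for pricing vertices at a quantile.

## 3 Properties of matchings with outside offers

### 3.1 Setup

For $h\in[0,1]^E$, let $H_h$ contain each edge $e$ independently with probability $h_e$, independently of $\mathcal R$. Put $F=H_h\cap\mathcal R$.

Each vertex $v$ receives an *offer* $T_v$, independent of everything else and uniform on
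$$
[t_v,b_v],\qquad b_v=t_v+\sigma_v,\qquad t_v\ge0,\quad\sigma_v>0.
$$
The *value* of a matching $N$ is $\sum_{uv\in N}(w_{uv}-T_u-T_v)$. Up to a term not depending on $N$, this is its weight plus the offers at the vertices it leaves unmatched.

Let $M=M(F)$ be the matching in $F$ of largest value, with ties resolved by a fixed ordering of all matchings of $G$. Let $U$ be its set of unmatched vertices. Let $W_v$ be the weight of the edge of $M$ at $v$, with $W_v=0$ for $v\in U$, and put $a_v=\mathbb EW_v$.

We use two elementary facts repeatedly:
$$
M(F)\subseteq F'\subseteq F\quad\Longrightarrow\quad M(F')=M(F),\tag{3.1}
$$
$$
uv\in F\quad\Longrightarrow\quad w_{uv}-T_u-T_v\le W_u+W_v.\tag{3.2}
$$
If (3.2) failed, replacing the edges of $M$ at $u$ and $v$ by $uv$ would increase the value.

Finally, fix a vertex $u$ and let $g(F)$ be the largest value of a matching in $F$ when $T_u$ is replaced by zero. The *marginal value* of $u$ is
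$$
Z_u(F)=g(F)-g(F-u)\ge0.
$$
It does not depend on $T_u$.

### 3.2 General results

Call the edge indicators of $F$ and the offers the *inputs*. A matching *uses* an input if it contains the corresponding edge or covers the corresponding vertex.

**Lemma 3.1.** *The following statements hold almost surely.*

*(a) If one input is redrawn independently, the set $U$ changes in at most two vertices. It does not change unless the old or the new optimal matching uses that input.*

*(b) A vertex $u$ belongs to $U$ if and only if $Z_u(F)<T_u$.*

*(c) If $F'$ is obtained from $F$ by deleting any number of edges, each of weight at most $\omega$, then $|Z_u(F)-Z_u(F')|\le\omega$ for every $u$.*

Part (a) limits how many vertices one input can affect. Part (c) limits the combined effect of all light edges on one vertex, which allows us to treat unbounded weight ratios.

For $\theta\in(0,1)$, let $\mathcal T_\theta$ be the set of unordered pairs of distinct vertices such that
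$$
\bigl|\operatorname{Cov}(\mathbf 1\{u\in U\},\mathbf 1\{v\in U\})\bigr|>\theta.
$$

**Theorem 3.1.** *For every choice of $h$, $t$ and $\sigma$,*
$$
\sum_{\{u,v\}\in\mathcal T_\theta}\min(\sigma_u,\sigma_v)\le\frac{384}{\theta^2}\,\mathrm{OPT}.
$$

The earlier $1-\varepsilon$ results obtain approximate independence by computing a nearly optimal matching with a local algorithm, at a cost that grows with the degree. Theorem 3.1 applies to an exact optimizer and permits dependence at any distance. An alternating path may be long, but switching it changes membership in $U$ only at its two ends.

## 4 Random set quantile sparsifier

The $\tau$-quantile of a random closed set consists of the points that it contains with probability at least $\tau$ (Molchanov, 2017). The relevant random set here is
$$
\mathcal S=\{(v,s):v\in V,\ 0\le s\le Z_v(F)\}.
$$
We want to place the offers at the boundary of its $(1-\varepsilon)$-quantile. Since the law of $\mathcal S$ depends on the offers, this is a fixed point problem.

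**Definition 2.** The offers are *calibrated* if, for every $v$,

(i) $\mathbb P(v\in U)\ge\varepsilon$, with equality when $t_v>0$;

(ii) $\sigma_v=\varepsilon a_v+\varepsilon\,\mathrm{OPT}/|V|$.

By Lemma 3.1(b), condition (i) gives $\mathbb P(Z_v<t_v)\le\varepsilon\le\mathbb P(Z_v<b_v)$. Thus the membership probability of $(v,s)$ in $\mathcal S$ crosses the level $1-\varepsilon$ within $[t_v,b_v]$. Condition (ii) keeps the total length of these intervals small.

**Proposition 4.1.** *Let $h\in[0,1]^E$ be any continuous function of $(t,\sigma)$, possibly constant. Then calibrated offers exist.*

Call an edge $uv$ *covered* if $b_u+b_v\ge(1-2\varepsilon)w_{uv}$. The next result shows that omitting covered edges costs little.

**Proposition 4.2.** *Under calibrated offers,*
$$
\mathbb Ew(M)\ge(1-10\varepsilon)\mathrm{OPT}-\sum_{e\ \mathrm{uncovered}}q_e(1-h_e)w_e.
$$

### 4.1 Nearly optimal degree

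The *quantile rule* retains every uncovered edge and phases out the others:
$$
h_{uv}=\min\left\{1,\ \frac{\bigl((1-\varepsilon)w_{uv}-b_u-b_v\bigr)_+}{\varepsilon w_{uv}}\right\}.\tag{4.1}
$$
Under this rule the sum in Proposition 4.2 vanishes.

To see why the degrees should be small, suppose that $v$ retains $d$ edges. Each neighbor is unmatched with probability at least $\varepsilon$. If these events were independent, $v$ would be unmatched with probability at most about $\exp(-\varepsilon pd)$. Calibration would then force $d\lesssim\ln(1/\varepsilon)/(\varepsilon p)$. Theorem 3.1 justifies this calculation outside a set of vertices that carries little weight.

**Theorem 4.1.** *For all $\varepsilon\in(0,1/2]$ and $p\in(0,1]$,*
$$
D(\varepsilon,p)=O\!\left(\frac{\ln(1/\varepsilon)}{\varepsilon p}+\frac1{\varepsilon^{18}}\right).
$$

In particular, $D(\varepsilon,p)$ is linear in $1/p$ and polynomial in $1/\varepsilon$. When $\varepsilon\le1/16$ and $p\le\varepsilon^{17}$, the bound matches Proposition 2.1 up to a factor $O(\ln(1/\varepsilon))$.

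### 4.2 Feasible version

The following procedure has one integer parameter $R$.

1. For each edge $e$ separately, simulate $R$ fresh copies of $\mathcal R$ and compute $M^*$ in each. Select $e$ if it appears in at least one of these matchings.
2. Delete all selected edges at vertices that have more than $3R$ selected edges. Output the remaining set $H$.

It requires $R|E|$ maximum weight matching computations, and its output always has maximum degree at most $3R$. Fresh simulations make the selections in step 1 independent across edges.

**Theorem 4.2.** *For an explicit choice of*
$$
R=O\!\left(\ln(1/\varepsilon)\Bigl(\frac1{\varepsilon^3p}+\frac1{\varepsilon^9}\Bigr)\right),
$$
*the output satisfies $\mathbb E\mu(H\cap\mathcal R)\ge(1-\varepsilon)\mathrm{OPT}$, where the expectation is over $H$ and $\mathcal R$.*

The Appendix proves Theorem 4.2 first, because it supplies a preliminary degree bound for Theorem 4.1.

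## 5 Conclusion

For every fixed accuracy, $O(1/p)$ nonadaptive tests per vertex suffice in any weighted matching market with independent edge realizations. As $p\to0$, the best constant lies between orders $1/\varepsilon$ and $\ln(1/\varepsilon)/\varepsilon$.

We have not determined whether the logarithm or the additive term in Theorem 4.1 is necessary, and we have not optimized the exponent 18. Theorem 4.1 is an existence result. Our polynomial-time guarantee is the weaker bound of Theorem 4.2.

## A Appendix

### A.1 Proof in Section 2

**Proof of Proposition 2.1.** In the illustrative design, take the least $j$ with $\rho=(1-p)^j<16\varepsilon$. Since $p\le1/2$ and $16\varepsilon\le1$, we have $\rho\ge8\varepsilon$. Let $n\to\infty$.

With probability tending to one, each side of the core has $(\rho+o(1))n$ stranded vertices. For any fixed $\delta>0$, the probability that some two sets of at least $\delta n$ vertices on opposite sides have no realized edge between them is at most $4^n(1-p)^{\delta^2n^2}\to0$. Hence a maximal matching among stranded vertices has $(\rho-o(1))n$ edges with probability tending to one. Matching every other core vertex to a leaf gives
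$$
2n(1-\rho)+\rho n-o(n)\le\mathrm{OPT}\le2n.
$$

Let $H$ have maximum degree $D$, so that it has at most $nD$ core edges. Every realized edge either meets a core vertex that is not stranded or joins two stranded vertices. Therefore
$$
\mathbb E\mu(H\cap\mathcal R)\le2n(1-\rho)+nDp\rho^2.
$$
If $H$ is an $\varepsilon$-sparsifier, then $\rho-Dp\rho^2-o(1)\le2\varepsilon\le\rho/4$. For large $n$, this gives $D\ge1/(2p\rho)\ge1/(32\varepsilon p)$. $\blacksquare$

### A.2 Proofs in Section 3

**Proof of Lemma 3.1.** The offers have a joint density. Almost surely, therefore, all offers are positive and any two matchings that cover different vertex sets have different values. We work on this event, for both offer vectors in part (a).

(a) Let $M$ and $M^\circ$ be the old and new optimal matchings. Their symmetric difference consists of alternating paths and cycles. The two unmatched sets differ exactly at the endpoints of the paths.

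Call a path *affected* if it contains the redrawn edge or ends at the vertex whose offer is redrawn. At most one path is affected, and one exists only if $M$ or $M^\circ$ uses the redrawn input.

Suppose that a path $P$ is unaffected. Then $M\triangle P$ and $M^\circ\triangle P$ are feasible in the old and new problems respectively, and the two switches change the values by opposite amounts. Neither change is positive, so both are zero. This is impossible, because $M$ and $M\triangle P$ cover different vertex sets.

(b) The best value of a matching that avoids $u$ is $g(F-u)$. A matching that covers $u$ has value at most $g(F)-T_u$, and this bound is attained when $Z_u>0$. Comparing the two values gives the claim.

(c) Compute values with $T_u=0$, and call the edges of $F\setminus F'$ *light*. Each light edge has value at most $\omega$. Let $N\subseteq F$ and $N'\subseteq F'$ be matchings, and designate one of them that avoids $u$. We claim that they can be modified, within $F$ and $F'$ respectively, so that the other one avoids $u$ and their total value falls by at most $\omega$.

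If both avoid $u$, there is nothing to prove. Otherwise $u$ is an endpoint of a path in $N\triangle N'$. If this path contains a light edge, remove from $N$ the first one encountered from $u$. This costs at most $\omega$. Now either both matchings avoid $u$, or the component of the symmetric difference at $u$ is a path without light edges. In the second case, switch that path in both matchings. This preserves feasibility and total value, and it exchanges which matching covers $u$. The claim follows.

Apply the claim to optimal matchings of $F$ and $F'-u$, and then to optimal matchings of $F-u$ and $F'$. This gives
$$
\bigl|g(F)+g(F'-u)-g(F-u)-g(F')\bigr|\le\omega.\qquad\blacksquare
$$

**Proof of Theorem 3.1.** Write $F_{>x}=\{e\in F:w_e>x\}$. Fix $s>0$ and put $F'=F_{>\theta s/8}$. Let $y$ and $y'$ be the indicator vectors of the unmatched sets of $M(F)$ and $M(F')$, computed with the same offers.

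*Step 1: total covariance in the truncated graph.* List the independent inputs of $M(F')$ as $\zeta_1,\ldots,\zeta_m$. Let $y'^{(i)}$ be the vector obtained by redrawing $\zeta_i$. The martingale differences of $y'$ are
$$
X_i=\mathbb E\bigl[y'-y'^{(i)}\mid\zeta_1,\ldots,\zeta_i\bigr],
$$
and $\operatorname{Cov}(y'_u,y'_v)=\sum_i\mathbb E[X_{i,u}X_{i,v}]$. By the triangle and Jensen inequalities,
$$
\sum_{u,v}|\operatorname{Cov}(y'_u,y'_v)|\le\sum_i\mathbb E\|X_i\|_1^2\le\sum_i\mathbb E\|y'-y'^{(i)}\|_1^2.
$$
By Lemma 3.1(a), the $i$th term on the right is at most $8\,\mathbb P(M(F')\text{ uses }\zeta_i)$. A matching uses three inputs per edge, so the sum is at most $24\,\mathbb E\nu(F')$. The sum over unordered pairs of distinct vertices is thus at most $12\,\mathbb E\nu(F')$.

*Step 2: restoring the light edges.* By Lemma 3.1(b), $y_u\ne y'_u$ requires $T_u$ to lie between $Z_u(F)$ and $Z_u(F')$. This interval is independent of $T_u$ and has length at most $\theta s/8$ by Lemma 3.1(c). Hence $\mathbb P(y_u\ne y'_u)\le\theta/8$ whenever $\sigma_u>s$. If $\min(\sigma_u,\sigma_v)>s$, then
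$$
|\operatorname{Cov}(y_u,y_v)-\operatorname{Cov}(y'_u,y'_v)|\le2\,\mathbb P(y_u\ne y'_u)+2\,\mathbb P(y_v\ne y'_v)\le\theta/2.
$$
Such a pair in $\mathcal T_\theta$ therefore has $|\operatorname{Cov}(y'_u,y'_v)|>\theta/2$. By Step 1,
$$
\#\bigl\{\{u,v\}\in\mathcal T_\theta:\min(\sigma_u,\sigma_v)>s\bigr\}\le\frac{24}{\theta}\,\mathbb E\nu(F_{>\theta s/8}).\tag{A.1}
$$

*Step 3: integration over scales.* Let $N$ be the greedy matching of $F$, formed in decreasing order of weight. Its edges of weight above $x$ form a maximal matching of $F_{>x}$, so $\nu(F_{>x})\le2|N\cap F_{>x}|$. Consequently,
$$
\int_0^\infty\nu(F_{>x})\,dx\le2w(N)\le2\mu(\mathcal R).
$$
Integrating (A.1) over $s>0$ gives the bound $(24/\theta)(8/\theta)\cdot2\,\mathrm{OPT}$. $\blacksquare$

### A.3 Proofs of Propositions 4.1 and 4.2

**Proof of Proposition 4.1.** Let $\bar w=\max_ew_e$ and $\kappa=\varepsilon\,\mathrm{OPT}/|V|$. Consider the box
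$$
(t,\sigma)\in[0,\bar w]^V\times[\kappa,\kappa+\bar w]^V.
$$
On this box the law of $(F,T)$ is continuous in total variation. Hence $\mathbb P(v\in U)$ and $a_v\in[0,\bar w]$ are continuous.

Map $t_v$ to the projection of $t_v+\varepsilon-\mathbb P(v\in U)$ onto $[0,\bar w]$, and map $\sigma_v$ to $\varepsilon a_v+\kappa$. Brouwer's theorem gives a fixed point, which satisfies (ii). If $t_v=\bar w$, then $v\in U$ almost surely and the map strictly decreases $t_v$. Thus $t_v<\bar w$ at the fixed point, and the fixed point equation gives (i). $\blacksquare$

**Proof of Proposition 4.2.** Since $M\subseteq\mathcal R$, we have $\sum_va_v=2\,\mathbb Ew(M)\le2\,\mathrm{OPT}$. Condition (ii) then gives
$$
\sum_v\sigma_v\le3\varepsilon\,\mathrm{OPT}.\tag{A.2}
$$
Every edge of $M$ has nonnegative value. By (i),
$$
\mathrm{OPT}\ge\mathbb Ew(M)\ge\sum_vt_v\,\mathbb P(v\notin U)=(1-\varepsilon)\sum_vt_v.
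$$
Using (i) again,
$$
\mathbb E\sum_{v\in U}T_v\le\varepsilon\sum_vt_v+\sum_v\sigma_v\le5\varepsilon\,\mathrm{OPT}.\tag{A.3}
$$

Compare $M$ with the matching $M^*\cap H_h\subseteq F$, which leaves the endpoints of $M^*\setminus H_h$ unmatched. By optimality of $M$ and the definition of a covered edge,
$$
\begin{aligned}
w(M)+\sum_{v\in U}T_v&\ge w(M^*\cap H_h)+\sum_{uv\in M^*\setminus H_h}(t_u+t_v)\\
&\ge(1-2\varepsilon)w(M^*)-\sum_v\sigma_v-\sum_{\substack{e\in M^*\setminus H_h\\ e\ \mathrm{uncovered}}}w_e.
\end{aligned}
$$
The set of uncovered edges is deterministic, and $H_h$ is independent of $M^*$. Taking expectations and applying (A.2) and (A.3) proves the result. $\blacksquare$

### A.4 Two auxiliary lemmas

Theorem 3.1 says little about vertices with small $\sigma_u$. Under calibration, however, such vertices are rarely matched by heavy edges. Fix $\theta\in(0,1)$ and, for $x>0$, define
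$$
B_u(x)=\begin{cases}\{u\in U\}&\text{if }\sigma_u\ge\varepsilon\theta x,\\ \{W_u\le x\}&\text{otherwise.}\end{cases}
$$
In both cases the event is determined by the matching $M$.

**Lemma A.1.** *Under calibrated offers, $\mathbb P(B_u(x))\ge\varepsilon$, and $W_u\le x$ on $B_u(x)$. If $u\ne v$ and $|\operatorname{Cov}(\mathbf 1_{B_u(x)},\mathbf 1_{B_v(x)})|>\theta$, then*
$$
\{u,v\}\in\mathcal T_\theta\qquad\text{and}\qquad x\le\frac{\min(\sigma_u,\sigma_v)}{\varepsilon\theta}.
$$

**Proof.** We always have $\{u\in U\}\subseteq B_u(x)\subseteq\{W_u\le x\}$, which gives the first statement. If $\sigma_u<\varepsilon\theta x$, then $a_u\le\sigma_u/\varepsilon<\theta x$. By Markov's inequality, $B_u(x)$ then fails with probability at most $\theta$, so its covariance with any event is at most $\theta$ in absolute value. A larger covariance therefore places both vertices in the first case of the definition. $\blacksquare$

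**Lemma A.2.** *Let $d$ be a positive integer with $\sum_{e\ni v}h_e\le d$ for every $v$. Obtain $H$ from $H_h$ by deleting all edges at vertices of degree above $3d$. Then*
$$
\mathbb E\mu(H\cap\mathcal R)\ge\mathbb E\mu(H_h\cap\mathcal R)-2\exp(-d)\sum_eh_ep_ew_e.
$$

**Proof.** Fix an edge and one of its endpoints. The number $X$ of other edges of $H_h$ at that endpoint is a sum of independent indicators with mean at most $d$. Hence $\mathbb E\exp(X)\le\exp(2d)$ and $\mathbb P(X\ge3d)\le\exp(-d)$. Given that an edge is selected and realized, it is therefore deleted with probability at most $2\exp(-d)$. The loss in $\mu$ is at most the total weight of the deleted realized edges. $\blacksquare$

### A.5 Proof of Theorem 4.2

We prove the guarantee $1-14\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/14$ then gives the theorem. Define $\gamma$ and $R$ by
$$
\frac1\gamma=\frac4{\varepsilon^3p}+\frac{6144}{\varepsilon^9},\qquad R=\left\lceil\frac{\ln(1/\varepsilon)}\gamma\right\rceil.
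$$
Step 1 of the procedure produces $H_h$ with $h_e=1-(1-q_e)^R$. Since $h_e\ge1-\varepsilon^{q_e/\gamma}$ and $z\mapsto1-\varepsilon^z$ is concave and increasing,
$$
(1-\varepsilon)\min(1,q_e/\gamma)\le h_e\le Rq_e.\tag{A.4}
$$
Take calibrated offers for this constant $h$. We bound the sum in Proposition 4.2.

By (A.4), edges with $q_e\ge\gamma$ contribute at most $\varepsilon\,\mathrm{OPT}$. Now let $e=uv$ be uncovered with $q_e<\gamma$. Put $\theta=\varepsilon^2/2$ and $x=\varepsilon w_e/2$, and abbreviate $B_u(x)$ and $B_v(x)$ to $B_u$ and $B_v$.

*Case 1: $|\operatorname{Cov}(\mathbf 1_{B_u},\mathbf 1_{B_v})|\le\theta$.* By Lemma A.1, $\mathbb P(B_u\cap B_v)\ge\varepsilon^2/2$. Let $A$ be the event that $M(F-e)$ has no edge of weight above $x$ at $u$ or $v$. This event is independent of $\{e\in F\}$.

On $B_u\cap B_v$ we have $e\notin M$, because $w_e>x$. Then $M(F-e)=M$ by (3.1), so $B_u\cap B_v\subseteq A$.

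On $A\cap\{e\in F\}$ we have $e\in M$. Otherwise (3.1) would give $M=M(F-e)$, and hence
$$
W_u+W_v\le\varepsilon w_e<w_e-T_u-T_v,
$$
where the last inequality holds because $e$ is uncovered. This contradicts (3.2).

Together with (A.4), these observations give
$$
\mathbb P(e\in M)\ge h_ep_e\,\mathbb P(A)\ge\frac{q_e}{2\gamma}\cdot p\cdot\frac{\varepsilon^2}2.
$$
The sum of $q_ew_e$ over the edges in Case 1 is therefore at most
$$
\frac{4\gamma}{p\varepsilon^2}\,\mathbb Ew(M)\le\varepsilon\,\mathrm{OPT}.
$$

*Case 2: $|\operatorname{Cov}(\mathbf 1_{B_u},\mathbf 1_{B_v})|>\theta$.* Lemma A.1 gives $\{u,v\}\in\mathcal T_\theta$ and $w_e\le2\min(\sigma_u,\sigma_v)/(\varepsilon^2\theta)$. Since $G$ is simple, Theorem 3.1 bounds the sum of $q_ew_e$ over these edges by
$$
\gamma\cdot\frac2{\varepsilon^2\theta}\cdot\frac{384}{\theta^2}\,\mathrm{OPT}=\frac{6144\gamma}{\varepsilon^8}\,\mathrm{OPT}\le\varepsilon\,\mathrm{OPT}.
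$$

Proposition 4.2 now gives
$$
\mathbb E\mu(H_h\cap\mathcal R)\ge\mathbb Ew(M)\ge(1-13\varepsilon)\mathrm{OPT}.
$$
By (A.4), Lemma A.2 applies with $d=R$. Step 2 of the procedure thus loses at most $2R\exp(-R)\mathrm{OPT}\le(2/R)\mathrm{OPT}\le\varepsilon\,\mathrm{OPT}$. $\blacksquare$

### A.6 Proof of Theorem 4.1

It suffices to prove the guarantee $1-26\varepsilon$ for $\varepsilon<1/26$. By Section A.5 and averaging, there is a deterministic subgraph that retains a $1-14\varepsilon$ fraction of the optimum and has maximum degree at most
$$
\Delta=O\bigl(\ln(1/\varepsilon)(\varepsilon^{-3}/p+\varepsilon^{-9})\bigr).
$$
Replace $G$ by this subgraph, and let $\mathrm{OPT}$ refer to the new instance. We will retain a $1-12\varepsilon$ fraction of it.

Take calibrated offers for the continuous rule (4.1). Proposition 4.2 gives
$$
\mathbb Ew(M)\ge(1-10\varepsilon)\mathrm{OPT}.\tag{A.5}
$$
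Put $\theta=\varepsilon^3/32$ and
$$
d=\left\lceil\max\left\{\frac{2\ln(2/\varepsilon)}{\varepsilon p},\ \frac1\theta,\ \frac{\sqrt{384\Delta}}{\varepsilon^2\theta^2}\right\}\right\rceil.
$$
Let $d_v=\sum_{e\ni v}h_e$, and call $v$ *crowded* if $d_v>d$.

*Step 1: a crowded vertex has many correlated pairs of neighbors.* Fix a crowded vertex $v$. Put $x=\varepsilon\sigma_v$ and
$$
S=\sum_{u:\,uv\in E}h_{uv}\mathbf 1_{B_u(x)}.
$$
Lemma A.1 gives $\mathbb ES\ge\varepsilon d_v$. If $h_{uv}>0$, then (4.1) implies $w_{uv}>b_v\ge\sigma_v$ and
$$
w_{uv}-T_u-T_v>\varepsilon w_{uv}>x.
$$
By (3.2), when $v\in U$ no edge of $F$ joins $v$ to a vertex $u$ for which $B_u(x)$ holds.

Define $B_u^-(x)$ and $S^-$ by evaluating the same conditions on $M(F-v)$ in place of $M$. When $v\in U$, they agree with $B_u(x)$ and $S$, by (3.1). Conditionally on $F-v$ and the offers, the probability that no edge of $F$ joins $v$ to a vertex satisfying $B_u^-(x)$ is
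$$
\prod_{u:\,uv\in E,\ B_u^-(x)}(1-h_{uv}p_{uv})\le\exp(-pS^-).
$$
Splitting the event $\{v\in U\}$ according to whether $S<\varepsilon d_v/2$, we obtain
$$
\varepsilon\le\mathbb P(v\in U)\le\mathbb P\Bigl(S<\frac{\varepsilon d_v}2\Bigr)+\exp\Bigl(-\frac{p\varepsilon d_v}2\Bigr)\le\frac{4\operatorname{Var}S}{\varepsilon^2d_v^2}+\frac\varepsilon2.
$$
The last step uses Chebyshev's inequality and the definition of $d$. Hence $\operatorname{Var}S\ge\varepsilon^3d_v^2/8=4\theta d_v^2$.

Let $\mathcal P_v$ be the set of unordered pairs of distinct neighbors $u,u'$ of $v$ such that $|\operatorname{Cov}(\mathbf 1_{B_u(x)},\mathbf 1_{B_{u'}(x)})|>\theta$. Expanding the variance and using $d_v\ge1/\theta$ gives
$$
\operatorname{Var}S\le d_v+\theta d_v^2+2|\mathcal P_v|\le2\theta d_v^2+2|\mathcal P_v|.
$$
It follows that
$$
|\mathcal P_v|\ge\theta d^2.\tag{A.6}
$$

*Step 2: crowded vertices carry little weight.* By Lemma A.1 with $x=\varepsilon\sigma_v$, every pair $\{u,u'\}\in\mathcal P_v$ belongs to $\mathcal T_\theta$ and satisfies
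$$
\sigma_v\le\frac{\min(\sigma_u,\sigma_{u'})}{\varepsilon^2\theta}.
$$
A pair has at most $\Delta$ common neighbors. By (A.6) and Theorem 3.1,
$$
\theta d^2\sum_{v\ \mathrm{crowded}}\sigma_v\le\frac\Delta{\varepsilon^2\theta}\sum_{\{u,u'\}\in\mathcal T_\theta}\min(\sigma_u,\sigma_{u'})\le\frac{384\Delta}{\varepsilon^2\theta^3}\,\mathrm{OPT}.
$$
Since $a_v\le\sigma_v/\varepsilon$ and $d^2\ge384\Delta/(\varepsilon^4\theta^4)$, we conclude that
$$
\sum_{v\ \mathrm{crowded}}a_v\le\varepsilon\,\mathrm{OPT}.\tag{A.7}
$$

*Step 3: the final subgraph.* Set $h'_e=0$ if $e$ has a crowded endpoint, and $h'_e=h_e$ otherwise. Removing the edges at crowded vertices from $H_h$ gives a copy of $H_{h'}$. It reduces the expected weight of $M$ by at most the sum in (A.7). By (A.5),
$$
\mathbb E\mu(H_{h'}\cap\mathcal R)\ge(1-11\varepsilon)\mathrm{OPT}.
$$

Greedy edge coloring partitions $E$ into at most $2\Delta$ matchings, so $\sum_ep_ew_e\le2\Delta\,\mathrm{OPT}$. Applying Lemma A.2 to $h'$ gives maximum degree at most $3d$, at a further loss of at most
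$$
4\Delta\exp(-d)\,\mathrm{OPT}\le\frac{4\Delta}{d^2}\,\mathrm{OPT}\le\varepsilon\,\mathrm{OPT}.
$$
The resulting subgraph is independent of $\mathcal R$. Some outcome of it therefore retains a $1-12\varepsilon$ fraction of $\mathrm{OPT}$, and hence a $1-26\varepsilon$ fraction of the original optimum.

It remains to bound $d$. The square of the third term in its definition is
$$
O(\Delta\varepsilon^{-16})=O\!\left(\frac{\ln(1/\varepsilon)}{\varepsilon p}\cdot\varepsilon^{-18}+\ln(1/\varepsilon)\,\varepsilon^{-25}\right).
$$
The arithmetic–geometric mean inequality now gives $d=O\bigl(\ln(1/\varepsilon)/(\varepsilon p)+\varepsilon^{-18}\bigr)$. $\blacksquare$
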